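# Probabilistic Checking in Perfect Zero Knowledge against a Constant Fraction of the Proof

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct constant-query PCPs that remain perfect zero knowledge (PZK) against a verifier who adaptively reads a *constant fraction* of the proof. For every $\eta>0$, and all time bounds $T$ and query bounds $b$ up to $2^{\mathrm{poly}(n)}$:

1. $\mathbf{NTIME}(T)$ has binary PCPs of length $(2+\eta)b+T\cdot\mathrm{polylog}\,T$ that are PZK against $b$ queries.
2. Over an alphabet of constant size, the length is $(1+\eta)b+T\cdot\mathrm{polylog}\,T$. The coefficient of $b$ cannot be below $1$ unless $\mathbf{NP}\subseteq\mathbf{BPP}$.

The honest verifier is non-adaptive. The simulator is straightline, uses fair coins, and answers $q$ queries in strict time $\mathrm{poly}(n+q)$, so the result covers $\mathbf{NEXP}$. The best previous length was $(T+b)\cdot\mathrm{polylog}(T+b)$, for polynomial $T$ and $b$ and with an expected-time simulator [PF26].

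Our main tool is a gap amplification step that doubles both the soundness gap and the fraction of the proof that can be simulated.

**Keywords:** probabilistically checkable proofs, zero knowledge, gap amplification, Reed–Solomon codes

## 1 Introduction

We study how long a probabilistically checkable proof (PCP) must be in order to hide its witness from a verifier who makes $b$ queries. No intractability assumptions are used.

### 1.1 Zero knowledge with a bounded number of queries

**Query bounds.** A verifier who reads all of a PCP cannot be simulated unless the language is easy. Zero knowledge for PCPs therefore comes with a *query bound* $b$ [KPT97].

**Two rounds.** Ben-Sasson, Chiesa, Forbes, Gabizon, Riabzev and Spooner [BCFGRS16], building on [BCGV16], gave two-round interactive oracle proofs for $\mathbf{NTIME}(T)$ that are PZK against $b$ queries. The length is $\tilde O(T+b)$ and the honest verifier makes polylogarithmically many queries. Their simulator is *succinct*: its running time is polynomial in the number of queries actually made, even if $T$ and $b$ are exponential.

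**One round.** Gur, O'Connor and Spooner [GOS25] obtained constant-query PZK PCPs of polynomial length. For polynomial $T$ and $b$, the length was then reduced to $\tilde O(T+b^2)$ [GSZ26], and to $\tilde O(T+b)$ by Park and Fan [PF26]. Appendix A gives more detail.

### 1.2 What fraction of the proof can be revealed?

In all of these constructions the query bound is a vanishing fraction of the length. One reason is that composition and gap amplification, which give constant query complexity, lengthen the proof while dividing the query bound by their locality. This raises the following question.

> *Can a proof that is checked with $O(1)$ queries be zero knowledge against a constant fraction of its own length?*

### 1.3 Results

**(1) PZK PCPs of length linear in the query bound.** The answer is yes.

**Theorem 1.1** (informal statement of Theorem 7.1). *For all $T,b\le 2^{\mathrm{poly}(n)}$, $\mathbf{NTIME}(T)$ has non-adaptive constant-query PCPs over an alphabet $\Sigma$, of length*
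$$\Big(\tfrac{|\Sigma|}{|\Sigma|-1}+\eta\Big)\,b+T\cdot\mathrm{polylog}\,T,$$
*that are PZK against $b$ queries with a succinct simulator. Here $\eta>0$ is any constant and $|\Sigma|$ is any constant power of two.*

Once $b\ge T\cdot\mathrm{polylog}\,T$, a malicious verifier may thus read 49% of a binary proof, or 99% of a proof over a large constant alphabet.

| | rounds | queries | length | $T,b$ |
|---|---|---|---|---|
| [BCFGRS16] | 2 | polylog | $\tilde O(T+b)$ | exponential |
| [GOS25] | 1 | $O(1)$ | $\mathrm{poly}(T+b)$ | exponential |
| [GSZ26] | 1 | $O(1)$ | $\tilde O(T+b^2)$ | polynomial |
| [PF26] | 1 | $O(1)$ | $\tilde O(T+b)$ | polynomial |
| Theorem 1.1, binary | 1 | $O(1)$ | $(2+\eta)b+\tilde O(T)$ | exponential |

If the length were at most $b$, running the verifier on a fully simulated proof would decide the language (see also [PF26]). So the dependence on $b$ is optimal up to a factor of $2+\eta$ for binary proofs, and up to $1+\eta$ over large alphabets. The theorem also answers two questions left open in [PF26]: whether quasilinear length is compatible with strict polynomial-time perfect simulation on fair coins, and whether it extends to superpolynomial query bounds.

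**(2) Amplifying zero knowledge.** The constant fraction comes from a general transformation.

**Theorem 1.2** (informal statement of Theorem 6.8). *A bounded-degree constraint system can be transformed, with constant blowup in size, so that its soundness gap and its simulatable fraction both double, until they reach an absolute constant.*

**What we do not achieve.** Our prover runs in time $\mathrm{poly}(T+b)$, whereas the prover of [BCFGRS16] is quasilinear. Our constants and the exponent in $\mathrm{polylog}\,T$ are very large, so the second term does not match the shortest PCPs without zero knowledge [GJ26]. We do not know whether the coefficient $2$ is optimal for binary proofs.

## 2 Techniques

We write a proof as a labeling of the edges of a graph whose nodes are constraints. A cheating prover makes some edges inconsistent, and a malicious verifier reads some edges. Most of our transformations treat these two sets of edges alike, so one count bounds both soundness and leakage.

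### 2.1 Amplifying the gap and the query bound together

We replace each node by a *committee* that holds its labels in secret-shared form, and each edge by a complete bipartite graph of messages. An old edge is then unaffected unless a constant fraction of the messages near it are inconsistent or read. This gives no gain by itself. The gain comes from packing messages that belong to about $t$ different old edges into one new edge, along walks in an expander. An $\varepsilon$ fraction of the packets then affects only an $O(\varepsilon/t)$ fraction of the old edges.

The walks and their second-moment analysis follow Dinur [Din07] and Radhakrishnan and Sudan [RS07]. The committees are in the tradition of [BGW88, IKOS07]. Fault-tolerant protocols have been used to amplify soundness in [BMVY25, BNZ26].

### 2.2 Returning to small nodes

Packing produces nodes of size $k=2^{O(t)}$. Replacing them by small nodes must lose a factor $o(\log k)$, or the gain is cancelled. Our basic gadget loses $\mathrm{polylog}\,k$, which is too much. We therefore amplify a second time, *inside* each gadget. There we can route onto $\mathbb F_2^m$, where walk steps commute and walks of length $r$ give a gain of $2^r$. This recovers the whole loss and leaves nodes of size $2^{O((\log\log k)^2)}$. A second use of the basic gadget then loses only $(\log\log k)^{O(1)}$.

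### 2.3 One tester and its dual

The basic gadget also starts the iteration, so it must be quasilinear and have a succinct simulator. We build it from the Reed–Solomon tester of [BS08], randomized at every level of its recursion. Randomizing every level is also the approach of [PF26]. Our randomization is different and works in characteristic two. A dimension count shows that $q$ queries reveal only the residue of the input modulo a polynomial of degree $O(q)$.

That polynomial may vanish where the witness is stored, so the witness must first be made safe to probe. For this we use the *dual* of the same tester, in the sense of Forney [For01]. Soundness of the tester becomes a leakage bound for its dual.

We take random low-degree extensions from [BCGV16], sampling by linear algebra from [BCFGRS16], and the composition of simulators from [GOS25].

### 2.4 Roadmap

| Section | Content | Simulatable fraction |
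|---|---|---|
| 4 | Reed–Solomon tester and its dual | |
| 5 | basic gadget (Theorem 5.1) | $1/\mathrm{polylog}$ |
| 6 | amplification (Theorem 6.8) | $\Omega(1)$ |
| 7 | PCPs for $\mathbf{NTIME}(T)$ (Theorem 7.1) | $1-1/\lvert\Sigma\rvert-\eta$ |

## 3 Definitions

### 3.1 Basic notations and tools

All fields have characteristic two. Distances count differing positions. $\mathrm{RS}[L,d]$ consists of the evaluations on $L$ of polynomials of degree less than $d$. If $L$ is an affine $\mathbb F_2$-subspace, its dual code is $\mathrm{RS}[L,|L|-d]$. We use freely that interpolation and multipoint evaluation have quasilinear complexity.

A *CSP of size $M$* has at most $M$ Boolean variables and at most $M$ constraints, each on at most three variables. An initial segment of the variables is designated as *ports*. The CSP is *explicit* if its $j$-th constraint is computable in time $\mathrm{polylog}\,M$.

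**Fact 3.1** ([PS94]; [BS08, Lemma 6.13]). *There is a constant $c_0$ with the following property. Let $A,B\subseteq\mathbb F$, $d_1\le|A|/8$ and $d_2\le|B|/8$. Let $R,C:A\times B\to\mathbb F$, where every $R(\cdot,\beta)$ has degree less than $d_1$ and every $C(\alpha,\cdot)$ has degree less than $d_2$. If $R$ and $C$ differ at $\varphi$ points, then some $Q$ with $\deg_XQ<d_1$ and $\deg_YQ<d_2$ differs from $R$ at no more than $c_0\varphi$ points.*

**Fact 3.2** ([PF79, GS89, FLMV05]). *For every language in nondeterministic quasilinear time and every length $\ell$, there is an explicit CSP of size $\ell\cdot\mathrm{polylog}\,\ell$ whose satisfying assignments, restricted to the ports, are exactly the length-$\ell$ strings of the language. A satisfying assignment is computable in polynomial time from an accepting run.*

**Fact 3.3.**

1. *The bitonic network sorts $2^m$ records in $O(m^2)$ layers, comparing positions that differ in one bit [Lei92].*
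2. *Let $\sigma$ be the cyclic shift on $\mathbb F_2^m$. The shuffle-exchange graph has edges $(u,\sigma u)$ and $(u,u+e_1)$. Any graph of degree $\Delta$ on at most $2^m$ vertices embeds in it, injectively on vertices, with at most $\Delta m^{O(1)}$ paths through each vertex [Lei92].*
3. *For every perfect square $N$ there is an $8$-regular graph on $N$ vertices whose nontrivial eigenvalues are at most $5\sqrt2$ in absolute value, with neighbors computable in time $\mathrm{polylog}\,N$ [HLW06, Section 8].*

### 3.2 Zero knowledge

A relation is in $\mathbf{NTIME}(T)$ if membership of $(x,w)$ is decidable in time $T(n)$, where $n=|x|$. Our PCPs have perfect completeness and soundness error $1/2$.

**Definition 3.4.** A PCP is *PZK against $b$ queries with a succinct simulator* if there is a stateful algorithm that, given only $x$, answers queries one at a time as follows. For every $(x,w)$ in the relation and every adaptive algorithm making at most $b$ queries, the answers are distributed exactly as for the honest proof. The algorithm uses fair coins and always produces its first $q$ answers within time $\mathrm{poly}(n+q)$.

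### 3.3 Networks and reductions

**Definition 3.5.** A *network* is a multigraph, possibly with dangling edges called *ports*. Each edge carries bit strings of a fixed width and has a positive integer weight, which is $1$ unless stated otherwise. Each node has a nonempty relation on the labels of its half-edges.

- An *assignment* chooses a member of each node's relation, called its *view*. An edge is *faulty* if its two ends receive different labels. A *solution* is an assignment with no faulty edge.
- The network has *complexity* $k$ if every node has weighted degree at most $k$ and a relation decided by a circuit of size at most $k$, counting inputs.
- It is *elementary* if all widths and weights are $1$ and all degrees are at most $3$.
- A network with $N$ nodes is *explicit* if a node's circuit and neighbors are computable in time $\mathrm{polylog}\,N$.

We pad networks with isolated nodes when convenient.

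**Definition 3.6.** A *reduction* from $\mathcal N$ to $\mathcal N'$ consists of a randomized *encoder*, mapping solutions $z$ of $\mathcal N$ to solutions of $\mathcal N'$, and a *simulator* with oracle access to $z$. For every fixed $z$, the simulator answers adaptive queries to edges of $\mathcal N'$ with exactly the encoder's distribution.

A set $S$ of edges of $\mathcal N'$ *exposes at most* $X$ if both of the following hold.

- *Soundness.* If some assignment of $\mathcal N'$ has all its faulty edges in $S$, then some assignment of $\mathcal N$ has faulty edges of total weight at most $X$.
- *Simulation.* While all queries lie in $S$, the simulator reads edges of total weight at most $X$.

If $X$ is a set of edges, we require instead that the faulty edges, respectively the edges read, lie in $X$.

Reductions compose, because a verifier together with one simulator is an adaptive verifier for the next.

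**Lemma 3.7** (gate expansion). *A network with $N$ nodes, unit weights and complexity $k$ reduces to an elementary network with $O(kN)$ nodes in which $s$ edges expose at most $ks$.*

*Proof.* Split edges into bits. Replace each node by its circuit, with fan-out trees and with the output forced to $1$. A query to a wire is answered by reading the edges of the node it came from. A node whose circuit contains a faulty wire gets an arbitrary view, and every other node keeps the view that its circuit accepts. ∎

The same construction applies when there are ports.

A *linear encoding* maps each $z$ in an $\mathbb F_2$-space to a uniformly random preimage $\pi$ under a fixed linear surjection. The coordinates of $\pi$ are linear functions of $\pi$.

**Lemma 3.8** (lazy sampling). *Fix a linear encoding, a set $S$ of coordinates, and a linear map $\Lambda$. Suppose every $z$ with $\Lambda z=0$ has a preimage vanishing on $S$. Then the distribution of $\pi|_S$ depends only on $\Lambda z$. Given $\Lambda z$, any coordinate in $S$ can be sampled exactly, conditioned on other coordinates in $S$, by Gaussian elimination and fair coins.*

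*Proof.* If $\Lambda z=\Lambda z'$, add a preimage of $z-z'$ that vanishes on $S$. This is a bijection between the two fibers and it preserves $\pi|_S$. So we may sample from the fiber of any such $z'$. The conditional distribution is uniform on an affine space. ∎

This rule needs no state beyond the earlier answers, so an exact simulator may switch to it at any time.

## 4 Reed–Solomon testers with small leakage

### 4.1 Lifts and the division property

Fix a monic $Z\in\mathbb F[X]$ of degree $s$ and a multiple $d$ of $s$. A *lift* of a polynomial $f$ of degree less than $d$ is a $Q\in\mathbb F[X,Y]$ with
$$\deg_XQ<2s,\qquad \deg_YQ<d/s,\qquad Q(X,Z(X))=f.$$
For $g\in\mathbb F[X]$, let $\tilde g$ be the unique polynomial with $\deg_X\tilde g<s$ and $\tilde g(X,Z(X))=g$. Its $Y$-degree is at most $(\deg g)/s$.

**Lemma 4.1.** *Let $J\subseteq\mathbb F[X,Y]$ be an ideal of codimension at most $k$. There is a nonzero $G$ of degree at most $k$ such that every multiple of $G$ of degree less than $d$ has a lift in $J$.*

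*Proof.* The map $G\mapsto\tilde G\bmod J$ is linear, and polynomials of degree at most $k$ form a space of dimension $k+1$. So $\tilde G\in J$ for some $G\ne0$. If $f=Gg$ has degree less than $d$, then $\tilde G\tilde g\in J$ is a lift of $f$. ∎

Consider a linear encoding of polynomials of degree less than $d$. Call $G\neq 0$ *good* for a set $S$ of coordinates if every multiple of $G$ of degree less than $d$ has a preimage vanishing on $S$. The encoding has the *division property* if every $S$ has a good polynomial of degree at most $|S|$. By Lemma 4.1, a uniformly random lift, read at points of $\mathbb F^2$, has this property.

**Lemma 4.2.** *An encoding with the division property has a simulator, polynomial-time in the length of the encoding, that accesses $f$ only through residues. After $q$ queries, all the moduli used divide one polynomial of degree at most $2q$, which depends only on the sequence of queries.*

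*Proof.* Let $G_1,G_2$ be good for $S$ and of degree at most $d/2$. Any multiple of their gcd of degree less than $d$ can be written as $a_1G_1+a_2G_2$ with $\deg a_1<\deg G_2$. Both terms then have degree less than $d$, so the gcd is good.

Hence, for $|S|\le d/2$, the monic good polynomial $G_S$ of least degree divides every good polynomial of degree at most $d/2$. In particular $G_S$ divides $G_{S'}$ when $S\subseteq S'$ and $|S'|\le d/2$. For each fixed degree, goodness is a linear condition, so $G_S$ can be computed.

Apply Lemma 3.8 with $\Lambda f=f\bmod G_S$. Once $|S|>d/2$, use a degree-$d$ multiple of the last modulus, which determines $f$. ∎

### 4.2 The tester

Set $\rho=1/32$. Let $L\subseteq\mathbb F$ be an affine subspace of size $N=2^m\le|\mathbb F|/2$.

**Construction 4.3.** The network $\mathcal T(L)$ has one port for each point of $L$, and its labels are field elements. If $m\le20$, it is a single node with relation $\mathrm{RS}[L,\rho N]$.

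Otherwise let $s=2^{\lfloor m/2\rfloor}$. Choose subspaces $U_0\subseteq U_1$ of the direction space of $L$, of sizes $s$ and $32s$. Let $Z$ be the vanishing polynomial of $U_0$, which is additive. Let $B=Z(L)$, and let $A$ be a coset of $U_1$ disjoint from $L$. For $\beta\in B$, let $L_\beta$ be the union of $A$ and the coset of $U_1$ containing $Z^{-1}(\beta)$. This is an affine subspace of size $64s$.

The network consists of a *row* $\mathcal T(L_\beta)$ for each $\beta\in B$ and a *column* $\mathcal T(B)$ for each $\alpha\in A$.

- Port $\alpha$ of row $\beta$ is joined to port $\beta$ of column $\alpha$.
- For $x\in Z^{-1}(\beta)$, port $x$ of row $\beta$ is port $x$ of $\mathcal T(L)$.
- The remaining row ports end in unconstrained nodes.

To encode $f$ of degree less than $\rho N$, choose a uniform lift $Q$ with $d=\rho N$. Then encode each $Q(\cdot,\beta)$ and each $Q(\alpha,\cdot)$ recursively and independently. This is a linear encoding, and its port labels are $f|_L$.

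**Lemma 4.4.** *For some $\kappa=\mathrm{polylog}\,|\mathbb F|$ the following hold.*

1. *$\mathcal T(L)$ has at most $\kappa N$ nodes and complexity $\kappa$. Its nodes can be described in time $\kappa$.*
2. *The port labels of an assignment with $\varphi$ faulty edges are within distance $\kappa\varphi$ of $\mathrm{RS}[L,2\rho N]$.*
3. *The encoding has the division property.*
4. *There is a simulator that answers $q$ queries in time $\mathrm{poly}(q+\log|\mathbb F|)$ by evaluating $f$ at $O(q^4)$ points of $L\cup A$.*

*Proof.* **Size.** Each level replaces $m$ by at most $m/2+6$, so the depth is at most $\log m$. The rows and columns have $96N$ ports in total, so each level multiplies the size by a constant. A node is named by its path in the recursion, which takes $m+O(\log m)$ bits. With canonical choices of the subspaces, its neighbors are found by linear algebra over $\mathbb F_2$.

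**Soundness.** Put $\eta_m=0$ for $m\le20$ and $\eta_m=\eta_{\lceil m/2\rceil}+2^{7-m/2}$ otherwise, so that $\eta_m<1$. We prove the claim by induction with the degree bound $(1+\eta_m)\rho N$.

Let $\kappa'$ be the factor for the rows and columns. Correct their port labels to polynomials $R_\beta$ and $C_\alpha$, changing at most $\kappa'\varphi$ labels in all. The two families then disagree on at most $(\kappa'+1)\varphi$ points of $A\times B$. Fact 3.1 gives $Q$ with $\deg_XQ<4s$ and $\deg_YQ<(1+\eta_{\lceil m/2\rceil})\rho N/s$ that disagrees with the rows at no more than $c_0(\kappa'+1)\varphi$ points.

A row with $R_\beta\ne Q(\cdot,\beta)$ contains at least $28s$ of these points and only $s$ ports of $\mathcal T(L)$. So the port labels are within $(c_0+1)(\kappa'+1)\varphi$ of $Q(X,Z(X))$, whose degree is less than $(1+\eta_m)\rho N$. Each level loses a constant factor.

**Division.** In the base case take $G=\prod_{x\in S}(X-x)$. Otherwise, assign each element of $S$ to one row or column containing it. Induction gives good polynomials $G_\beta$ and $G_\alpha$ of total degree at most $|S|$. Apply Lemma 4.1 to the ideal of all $P$ such that $G_\beta\mid P(X,\beta)$ for every $\beta$ and $G_\alpha\mid P(\alpha,Y)$ for every $\alpha$. Each row and column of the resulting lift has an encoding that vanishes on its part of $S$.

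**Succinct simulation.** In the base case we evaluate $f$ at the queried ports. Otherwise we run simulators for the rows and columns that have been queried. They request values of $Q$ on the corresponding lines of $\mathbb F^2$. We answer by the first rule that applies.

(a) *At most $s/64$ points have been requested.* Return $f(x)$ at a point $(x,Z(x))$, and a fresh uniform value at any other new point. This is exact because $Q=\tilde f+(Y-Z(X))R$, where $R$ is uniform with $\deg_XR<s$ and $\deg_YR<\rho N/s-1$. The values of $R$ at any $s/64$ points are independent and uniform.

(b) *$q\le s$.* Evaluate $f$ at the roots of $G=\prod(Z-\beta)\prod(X-\alpha)$, where the products range over the queried rows and columns, and use Lemma 3.8. The lemma applies because these roots are distinct, as $A\cap L=\emptyset$. An $f$ that vanishes on them equals $Gg$. It has the lift $\tilde g\prod(Y-\beta)\prod(X-\alpha)$, which vanishes on all queried lines.

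(c) *$q>s$.* Evaluate $f$ on all of $L$ and use Lemma 3.8.

In every case $f$ is evaluated at no more than $4q\sqrt N$ points. Applying this bound to the rows and columns, they request at most $32q\sqrt s$ points. So rule (a) stays in force while $q\le2^{-11}\sqrt s$, and it makes at most one evaluation per request. For larger $q$ we have $2N\le2^{46}q^4$. By induction there are at most $2^{46}q^4$ evaluations. Linear algebra is used only in sub-testers of size $O(q^4)$, which gives the time bound. ∎

### 4.3 The dual tester

**Lemma 4.5.** *There is a network $\mathcal T^*(L)$ with ports $L$ that satisfies Lemma 4.4(1) and has the following properties, for some $\kappa^*=\mathrm{polylog}\,|\mathbb F|$.*

1. *The port labels of every solution lie in $\mathrm{RS}[L,2\rho N]$.*
2. *Every $f$ of degree less than $\rho N$ can be encoded as a solution with port labels $f|_L$. A simulator for this encoding answers $q$ queries after reading at most $\kappa^*q$ values of $f$ on $L$. Both run in time $\mathrm{poly}(|\mathbb F|)$.*

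*Proof.* All relations of $\mathcal T=\mathcal T(L)$ are linear. Let $\mathcal T^\perp$ be the same graph with each relation replaced by its orthogonal complement. For a set $S$ of non-port edges, let $\mathcal K_S$ be the space of port labelings of assignments of $\mathcal T$ whose faulty edges lie in $S$.

**Claim.** *A vector $y$ is the port labeling of a solution of $\mathcal T^\perp$ vanishing on $S$ if and only if $y\perp\mathcal K_S$.*

Regard the views of an assignment of $\mathcal T$ as vectors indexed by edges, and add them. The sum is $(a,e)$, where $a$ is the port labeling and $e$ is supported exactly on the faulty edges. A labeling $(y,u)$ solves $\mathcal T^\perp$ if and only if $\langle u,e\rangle=\langle y,a\rangle$ for all such pairs. This linear system has a solution $u$ supported outside $S$ exactly when $\langle y,a\rangle=0$ whenever $e$ is supported in $S$. This proves the claim.

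**The code of $\mathcal T^\perp$.** We have $\mathrm{RS}[L,\rho N]\subseteq\mathcal K_\emptyset\subseteq\mathrm{RS}[L,2\rho N]$. So solutions of $\mathcal T^\perp$ have port labels in $\mathrm{RS}[L,31\rho N]$, and every $y\in\mathrm{RS}[L,30\rho N]$ occurs. Encode such a $y$ by a uniform solution with these port labels.

**Simulation.** Suppose $6\kappa|S|\le N$. By Lemma 4.4(2), each $a\in\mathcal K_S$ is a word of $\mathrm{RS}[L,2\rho N]$ plus an error of weight at most $\kappa|S|$. Three such errors cannot sum to a nonzero codeword, so the error is unique and is a linear function of $a$.

The errors therefore form a linear space. Let $I_S$ be its support. A random member is nonzero on at least half of $I_S$ in expectation, so $|I_S|\le2\kappa|S|$. The set $I_S$ grows with $S$, and it is found by decoding a basis of $\mathcal K_S$.

If $y\in\mathrm{RS}[L,30\rho N]$ vanishes on $I_S$, then $y\perp\mathcal K_S$. By the claim and Lemma 3.8, it suffices to read $y$ on $I_S$ and on the queried ports. When $6\kappa|S|>N$, read all of $y$.

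**Lowering the degree.** Let $\mathcal T^*(L)$ have $30$ copies of $\mathcal T^\perp$. For each $x\in L$, a node passes $x^{j\rho N}$ times the label of port $x$ to copy $j$, for $0\le j\le29$. If $\deg f<\rho N$, every copy receives a word of $\mathrm{RS}[L,30\rho N]$.

Conversely, let $f$ interpolate the port labels of a solution. If $\deg f<(32-j)\rho N$, then $X^{j\rho N}f$ has degree less than $N$, and copy $j$ forces $\deg f<(31-j)\rho N$. Taking $j=0,\dots,29$ in turn gives $\deg f<2\rho N$. ∎

## 5 Perfect zero knowledge gadgets with polylogarithmic loss

**Theorem 5.1.** *Let $\Psi$ be a CSP of size $M$. For some $\lambda=\mathrm{polylog}\,M$ there is a network $\mathcal G(\Psi)$ with the same ports, at most $\lambda M$ nodes, and complexity $\lambda$. A $\mathrm{poly}(M)$-time encoder maps each satisfying assignment $z$ to a solution with the same port values. Moreover:*

1. *An assignment with $\varphi\le M/\lambda$ faulty edges has port labels within distance $\lambda\varphi$ of those of a satisfying assignment of $\Psi$.*
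2. *There is a simulator with oracle access to $z$ that, after $q$ queries, has read at most $\lambda q$ ports. It reads no other variable unless $q>M/\lambda$.*
3. *If $\Psi$ is explicit, so is $\mathcal G(\Psi)$. In that case a second simulator, with access only to the ports, answers any $q\le M/\lambda$ queries in time $\mathrm{poly}(q+\log M)$.*

### 5.1 Arithmetization

The following is a standard use of sorting networks, as in [BFLS91].

**Lemma 5.2.** *Given $\Psi$, there are $h=2^m=\Theta(M)$ with $h\ge M$, a number $c=\mathrm{polylog}\,M$, a table $\tau:\mathbb F_2^m\to\{0,1\}^{\le c}$, a set $E\subseteq\mathbb F_2^m$ of size $O(m)$, and $\mathrm{polylog}\,M$ quadratic polynomials $p$ over $\mathbb F_2$ such that the equations*
$$p\big(\tau(u),(w(u+e))_{e\in E}\big)=0\qquad\text{for all $p$ and all }u\in\mathbb F_2^m,$$
*in an unknown $w=(w_1,\dots,w_c):\mathbb F_2^m\to\mathbb F^c$, have the following properties.*

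1. *In every solution, $w_1$ lists the ports of a satisfying assignment of $\Psi$, followed by zeros.*
2. *Every satisfying assignment $z$ gives a solution with the same ports. Each $w(u)$ is a function of $\mathrm{polylog}\,M$ variables of $z$, which can be identified in time $\mathrm{poly}(M)$.*

*If $\Psi$ is explicit, one can take $\tau(u)=u$.*

*Proof.* View positions as integers. Let $E$ contain the numbers $2^j$ and $2^j-1$, so that consecutive positions differ, under XOR, by an element of $E$.

Each position starts with a record consisting of a variable name and a bit. Port $u$ is recorded at position $u$, with bit $w_1(u)$. Each constraint gets an aligned block of four later positions. Three of them hold records of its variables, and the fourth checks the constraint. Unused records have a dummy name and bit $0$.

Let $w(u)$ store the record at position $u$ in every layer of a bitonic network that sorts by name. Position $u$ checks its initial record and its comparators. In the last layer it checks that its bit equals the next position's bit whenever their names agree. Non-port positions also check that $w_1(u)=0$.

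One circuit of size $\mathrm{polylog}\,M$ performs these checks, given a description $\tau(u)$ of $u$ and its role. Add the gate values to $w(u)$, and take the gate equations together with Booleanity equations. Property 1 follows. Property 2 holds because the route of a record depends only on the names. If $\Psi$ is explicit, the circuit computes the role of $u$ itself. ∎

**Construction 5.3.** Let $|\mathbb F|=512h$. Identify $\mathbb F_2^m$ with a subspace $H$ of a subspace $L_0\subseteq\mathbb F$ of size $128h$. Let $L_1$ be another coset of $L_0$, and put $L=L_0\cup L_1$. Let $\hat\tau$ interpolate $\tau$ coordinatewise in degree less than $h$, and let $Z_H$ be the vanishing polynomial of $H$.

The encoder chooses each $W_j$ uniformly of degree less than $2h$ subject to $W_j|_H=w_j$. It defines $B_p$, of degree less than $3h$, by
$$Z_H(X)\,B_p(X)=p\big(\hat\tau(X),(W(X+e))_{e\in E}\big).\tag{1}$$
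The network has a tester on $L$ for $W_1$, and a tester on $L_1$ for each other $W_j$ and each $B_p$. The testers are either all of type $\mathcal T$ or all of type $\mathcal T^*$. Each tester $\mathcal T$ has its top-level set $A$ outside $L$.

For each $x\in L_1$, a *check node* verifies all identities (1) at $x$. Equality nodes copy each port label of a tester to the check nodes that use it. They also copy $W_1(u)$ to port $u$ of the network, requiring it to be a bit.

This network has $M\cdot\mathrm{polylog}\,M$ nodes and complexity $\mathrm{polylog}\,M$. It is explicit if $\Psi$ is, because $Z_H$ and the interpolants of the bits of $u$ are additive polynomials with $O(m)$ terms.

**Lemma 5.4.** *In Construction 5.3, the polynomials $W_j$ and $B_p$ can be simulated under residue queries as follows.*

1. *Suppose all moduli used for $W_j$ divide a polynomial $G$. If $\deg G\le h$, then $w_j$ is read only at roots of $G$. If $\deg G>h$, all $h$ values of $w_j$ may be read.*
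2. *$B_p\bmod G$ is determined by the $W_j$ modulo $\prod_{e\in E}G(X+e)^2$. For $x\notin H$, the value $B_p(x)$ is determined by the values $W_j(x+e)$.*

*Proof.* Suppose $\deg G\le h$ and $w_j$ vanishes at the roots of $G$ in $H$. By the Chinese remainder theorem, some polynomial of degree less than $2h$ equals $w_j$ on $H$ and is divisible by $G$. So Lemma 3.8 gives the first item.

For the second, (1) determines $Z_HB_p$ modulo $G^2$. This determines $B_p$ modulo $G$ because $Z_H$ is squarefree. The statement about values is immediate from (1). ∎

### 5.2 Proof of Theorem 5.1

Apply Construction 5.3 to $\Psi$ with the testers $\mathcal T^*$. Expand the result into gates, and view it as a CSP $\Psi'$ of size $M\cdot\mathrm{polylog}\,M$ with the same ports. Let $\mathcal G(\Psi)$ be the result of applying Construction 5.3 to $\Psi'$ with the testers $\mathcal T$. We call these the first and second pass. Completeness, size and explicitness follow from the construction.

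**Soundness.** Consider an assignment of the second pass with $\varphi$ faulty edges. By Lemma 4.4(2), each tester's port labels are within $\kappa\varphi$ of a polynomial of degree less than $16h$. All but $\varphi\cdot\mathrm{polylog}\,M$ check nodes see the true values of these polynomials.

Both sides of (1) have degree less than $32h$, while $|L_1|=128h$. So (1) holds identically if $\varphi\le M/\lambda$. The restrictions to $H$ then solve the equations of Lemma 5.2. Hence the port labels are within $\lambda\varphi$ of those of a satisfying assignment of $\Psi'$.

That assignment is a solution of the first pass. The same argument, with $\varphi=0$ and Lemma 4.5(1), gives a satisfying assignment of $\Psi$ with the same ports.

**Simulation.** In the first pass, Lemmas 4.5 and 5.4 reduce $q$ queries to $q\cdot\mathrm{polylog}\,M$ evaluations of the $W_j$. Only $W_1$ is ever evaluated on $H$, where its values are ports or zeros. So only ports are read, at most one per evaluation, until the number of evaluations exceeds $h$.

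In the second pass, Lemmas 4.2, 4.4(3) and 5.4 reduce $q$ queries to residues of the $W_j$ modulo polynomials of degree $q\cdot\mathrm{polylog}\,M$. These require $q\cdot\mathrm{polylog}\,M$ values $w(u)$, and hence that many variables of $\Psi'$. The first-pass simulator supplies them. This proves item 2.

**Succinct simulation.** Let $h$ refer to the second pass; we may assume it is large. For the first $h^{1/5}$ queries, simulate the testers by Lemma 4.4(4). This evaluates the $W_j$ at no more than $h^{4/5}\,\mathrm{polylog}\,M\le h/2$ points. Those points lie outside $H$, except for evaluations of $W_1$ that return ports or zeros. Outside $H$ the values are independent and uniform, so this phase takes time $\mathrm{poly}(q+\log M)$.

After that, time $\mathrm{poly}(M)$ is also $\mathrm{poly}(q)$, and we switch to the simulator of item 2. The earlier evaluation points are kept as linear factors of the moduli in Lemma 5.4. For $q\le M/\lambda$ the moduli still have degree at most $h$, and the extra factors require reading only ports. ∎

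## 6 Gap amplification that amplifies zero knowledge

Networks in this section have no ports.

### 6.1 Replacing nodes by gadgets

**Lemma 6.1** (sharing). *Let $\mathcal N$ have complexity $k$, and put $K=4k$. Then $\mathcal N$ reduces to a network $\mathcal N^K$ in which each edge of weight $\omega$ is replaced by $K\omega$ parallel edges of unit weight and width $O(\log k)$. Any $s$ new edges expose at most $4s/K$. A node with $\nu$ new edges has a circuit of size $\nu\cdot\mathrm{polylog}\,k$.*

*Proof.* Store the bits of a label as the values, at $k$ fixed points, of a uniformly random polynomial of degree less than $K\omega/2$. The new edges carry its values at $K\omega$ other points. Each node interpolates, checks the degree, and checks its old relation.

Encodings of different labels differ in more than $K\omega/2$ places, which gives soundness. Any $K\omega/4$ values are independent and uniform. So the simulator reads the old edge only when more values than that are queried, and then it continues by Lemma 3.8. ∎

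**Lemma 6.2** (substitution). *For some $\lambda=\mathrm{polylog}\,k$, each node $v$ of $\mathcal N^K$, of degree $\nu_v$, can be replaced by a gadget with at most $\lambda\nu_v$ nodes and complexity $\lambda$. A set consisting of $s_0$ edges of $\mathcal N^K$ and $s_v$ edges inside each gadget $v$ exposes at most*
$$s_0+\sum_v\min(\nu_v,\lambda s_v)$$
*edges of $\mathcal N^K$.*

*Proof.* Apply Theorem 5.1 to the CSP given by the circuit of $v$, adding a node that splits each incident edge into bits. For soundness, give $v$ the view closest to its gadget's port labels, and use Theorem 5.1(1). For simulation use Theorem 5.1(2). The non-port variables are gate values, which can be computed by reading all $\nu_v$ edges. They are needed only when $\lambda s_v\ge\nu_v$. ∎

Combining these two lemmas with Lemma 3.7 gives the following.

**Corollary 6.3.** *A network with total weight $W$ and complexity $k$ reduces to an elementary network with at most $\lambda kW$ nodes in which $s$ edges expose at most $\lambda s/k$, where $\lambda=\mathrm{polylog}\,k$.*

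### 6.2 Committees

**Construction 6.4.** Let $\mathcal N$ have complexity $k$, and let $D\ge32$. The *channels* of $\mathcal N$ are its edges, each with an orientation, together with one *inner* channel from each node to itself.

The network $\mathcal N[D]$ has $D$ nodes $(u,i)$, called *seats*, for each node $u$. For each channel from $u$ to $v$ and all $i,j\in[D]$, it has an edge from $(u,i)$ to $(v,j)$, called *message* $(i,j)$ of that channel.

*Encoder.* Put $s=\lfloor D/16\rfloor$, $Z=X^s$, $r=s^2$ and $d=2r-s$. Fix distinct elements $\gamma_1,\dots,\gamma_D$ of a field of size $O(D)$. Express the relation of each node by quadratic equations $p$ over $\mathbb F_2$ in its label bits and gate values. Each equation has at most three variables, and Booleanity equations are included.

For each bit $z$ of an edge label and each gate value $z$, choose
$$f_z=zX^r+(\text{a uniform polynomial of degree less than }r-s).$$
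For each equation $p$ put
$$f_p=X^{2r}\,p\big((f_z/X^r)_z\big).\tag{2}$$
Since $p$ is satisfied, $\deg f_p<d$. Choose an independent uniform lift of every $f_z$ and $f_p$.

Message $(i,j)$ carries values of lifts at $(\gamma_j,\gamma_i)$. On an edge channel these are the lifts for that edge's bits. On the inner channel of $u$ they are the lifts for all variables and equations of $u$.

*Relations.* Seat $(u,i)$ makes three checks.

1. For each lift, the inner messages $(i,\cdot)$ form a row polynomial of degree less than $2s$. These row polynomials satisfy (2) modulo $X^s-\gamma_i$.
2. For each lift, the inner messages $(\cdot,i)$ form a column polynomial of degree less than $d/s$.
3. Each of its messages on an edge channel agrees with the inner message that has the same pair of indices.

Honest encodings pass these checks, and $\mathcal N[D]$ has complexity $\mathrm{poly}(kD)$.

Fix a sufficiently small absolute constant $\delta>0$. A channel is *heavy* for a set $S$ if $S$ contains more than $\delta D^2$ of its messages.

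**Lemma 6.5.** *A set $S$ of messages exposes only the heavy edges and the edges at nodes whose inner channel is heavy.*

*Proof.* **Soundness.** Suppose the inner channel of $u$ is not heavy. For each lift, the senders' rows and the receivers' columns disagree at no more than $\delta D^2$ points. Fact 3.1 gives a polynomial $Q$ within $c_0\delta D^2$ of the rows. All but $2c_0\delta D$ of the rows are then rows of $Q$. Let $f=Q(X,X^s)$, so that $\deg f<d+s=2r$.

An identity (2) involves at most four lifts. It therefore holds for the decoded polynomials modulo $X^s-\gamma_i$ for at least $D/2$ indices $i$. These moduli are coprime and have total degree at least $8r$, while both sides have degree less than $4r$. So (2) holds exactly, and $p((f_z/X^r)_z)=f_p/X^{2r}$ vanishes at infinity.

The Booleanity equations now show that each $f_z/X^r$ has a finite value at infinity, equal to $0$ or $1$. These values satisfy every equation, so they define a view of $u$. Nodes with a heavy inner channel get arbitrary views.

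Now let $e=(u,v)$ be an edge such that $e$ and both inner channels are not heavy. By check 3, the polynomials decoded at $u$ and at $v$ for a bit of $e$ differ on at most $(2c_0+2)\delta D^2$ grid points. Their individual degrees are less than $D/8$, so they are equal. Hence $e$ is not faulty.

**Simulation.** Simulate each lift by Lemma 4.2, and compute residues of $f_p$ from residues of the $f_z$ using (2). Read an edge as soon as it, or the inner channel of one of its ends, becomes heavy. When an inner channel becomes heavy, also compute that node's gate values.

Consider a bit $z$ that is still unknown. Its own lift has been queried at no more than $3\delta D^2$ points. It also enters the equations of at most two nodes. The equation lifts of one node receive the same sequence of at most $\delta D^2$ queries, so they share their moduli.

Thus $f_z$ has been needed only modulo a polynomial of degree at most $10\delta D^2\le r-s$. Such a residue is uniform whatever the value of $z$. So Lemma 3.8 samples these residues without $z$, and continues exactly once $z$ is known. ∎

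### 6.3 Packing

A *packing* of $\mathcal N[D]$ partitions the seats into *groups* and the messages into *packets*. All messages of a packet must have their senders in one group and their receivers in one group. Merging groups into nodes and packets into edges gives a network with the same assignments. A set of packets is identified with the set of messages it contains.

**Lemma 6.6.** *Let the messages of a set $\mathcal C$ of channels be partitioned into packets. For $F\subseteq\mathcal C$, let $n_F(P)$ count the messages of packet $P$ that belong to channels in $F$. Suppose that for every $F$, writing $\mu=|F|/|\mathcal C|$,*
$$\sum_Pn_F(P)^2\le a(1+t\mu)|F|D^2.\tag{3}$$
*Then for $\varepsilon\le\delta^2/(2a)$, any $\varepsilon|\mathcal C|D^2/t$ packets make at most $2a\varepsilon|\mathcal C|/(\delta^2t)$ channels of $\mathcal C$ heavy.*

*Proof.* Let $F$ be the set of heavy channels. By Cauchy–Schwarz,
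$$(\delta|F|D^2)^2\le\frac{\varepsilon|\mathcal C|D^2}{t}\cdot a(1+t\mu)|F|D^2.$$
So $\delta^2\mu\le a\varepsilon/t+a\varepsilon\mu$, and the last term is at most $\delta^2\mu/2$. ∎

### 6.4 Small nodes at small loss

**Lemma 6.7.** *Every regular network $\mathcal N$ with unit weights and complexity $k$ reduces to an elementary network, say with $N'$ nodes, in which any $\varepsilon N'$ edges expose at most a $(\log\log k)^{O(1)}\varepsilon$ fraction of the edges of $\mathcal N$.*

*Every node of $\mathcal N$ is replaced by the same number of nodes. The replacement depends only on $k$, the node's relation, and the orientation of its edges.*

*Proof.* **Step 1: clusters.** Apply Lemmas 6.1 and 6.2. All nodes of $\mathcal N^K$ have the same degree $\nu$. Using Fact 3.3(2), embed each gadget in its own shuffle-exchange graph on $\mathbb F_2^m$, called a *cluster*, where $\nu\le2^m\le\nu\cdot\mathrm{polylog}\,k$.

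Each cluster edge carries the labels of the paths through it, and intermediate vertices check that these labels pass unchanged. A cluster edge exposes only the $\mathrm{polylog}\,k$ gadget edges routed through it. The edges of $\mathcal N^K$ become *cross edges* between clusters. The resulting network has complexity $\mathrm{polylog}\,k$.

Apply Construction 6.4 to it, with $D$ chosen below. Suppose a set of messages makes $h_0$ cross channels heavy, and $h_v$ channels heavy within each cluster $v$. By Lemmas 6.2 and 6.5, for some $\lambda=\mathrm{polylog}\,k$ it exposes at most
$$h_0+2\sum_v\min(\nu,\lambda h_v)\tag{4}$$
edges of $\mathcal N^K$.

**Step 2: packing.** Let $t=2^r$ be the least power of two that is at least $\max(2,\lambda2^m/\nu)$. Then $r=O(\log\log k)$.

Some multiset of $O(mr)$ vectors in $\mathbb F_2^m$ has all nontrivial Fourier coefficients at most $r^{-1/2}$ in absolute value, as a random choice shows. Adding all cyclic shifts gives a multiset $B$ with the same bound, whose entries are permuted by $\sigma$. We may assume $|B|\ge\max(r,32)$, and we treat repeated entries as distinct.

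Take $D=|B|^r$ and index seats by $\vec b\in B^r$. Within each cluster, put seat $(u,\vec b)$ in group $u+\sum_ib_i$.

The channels of a cluster form three families $\{(u,g(u))\}_u$, where $g$ is the identity, $\sigma$, or translation by $e_1$. Fix a family, and write the receiver's index as the image of some $\vec b'\in B^r$ under the linear part of $g$. Message $(u,\vec b,\vec b')$ then goes from group $u+\sum_i b_i$ to group $g(u+\sum_i b'_i)$.

Both groups are unchanged if we swap $b_i$ with $b'_i$ and add $b_i+b'_i$ to $u$. Let the packets be the orbits of these $r$ commuting involutions. An orbit has size $2^{|\{i\,:\,b_i\ne b'_i\}|}$, so the family has
$$2^mD^2\Big(\frac12+\frac1{2|B|}\Big)^r\le\frac{3\cdot2^mD^2}{t}$$
packets. Identify a set $F$ of channels in the family with a subset of $\mathbb F_2^m$ of density $\mu$. The Fourier bound gives
$$\frac{\sum_Pn_F(P)^2}{|F|D^2}\le\sum_{I\subseteq[r]}\Pr_{u\in F,\ \vec b,\vec b'}\Big[u+\sum_{i\in I}(b_i+b_i')\in F\Big]\le\sum_{I\subseteq[r]}\big(\mu+r^{-|I|}\big)\le t\mu+3.$$
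So (3) holds with $a=3$.

Give each of these packets weight $\omega=\lceil t\nu/2^m\rceil$. Each message of a cross channel forms its own packet, of weight $1$.

**Step 3: counting.** Consider $s$ packets of one family in one cluster, and put $\varepsilon=st/(2^mD^2)$. If $\varepsilon\le\delta^2/6$, Lemma 6.6 gives $O(\varepsilon2^m/t)$ heavy channels, which contribute $O(\varepsilon\nu)$ to (4). Otherwise the whole cluster contributes at most $2\nu=O(\varepsilon\nu)$. In both cases the contribution is $O(\omega s/D^2)$, because $\varepsilon\nu\le\omega s/D^2$.

A heavy cross channel requires packets of weight more than $\delta D^2$. Hence packets of total weight $X$ expose $O(X/D^2)$ edges of $\mathcal N^K$, and so $O(X/(D^2K))$ edges of $\mathcal N$.

The total weight is $O(\nu D^2)$ per cluster, that is, $O(D^2K)$ per edge of $\mathcal N$. Up to this point, therefore, fractions grow only by an absolute constant.

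**Step 4: gadgets again.** Each group has $D$ seats, so the packed network has complexity
$$k'=\mathrm{poly}(D\omega\log k)=2^{O((\log\log k)^2)}.$$
Apply Corollary 6.3, and pad all clusters to a common size. This loses a factor $\mathrm{polylog}\,k'=(\log\log k)^{O(1)}$. ∎

### 6.5 The amplification step

**Theorem 6.8** (formal statement of Theorem 1.2). *There are absolute constants $\varepsilon_*>0$ and $C$ with the following property. Every elementary network with $N$ nodes reduces to an elementary network with $N'\in[2N,CN]$ nodes in which, for all $\varepsilon\le\varepsilon_*$, any $\varepsilon N'$ edges expose at most $\varepsilon N/2$ edges.*

*Describing a new node, or simulating one query, takes $O(1)$ accesses to the old network and its solution. The additional time is polynomial in $\log N$ and the number of earlier queries. The encoder runs in polynomial time.*

*Proof.* Pad the network to a square number $N_1\le4N$ of nodes. Form a $12$-regular graph $\Gamma$ from its edges, the expander of Fact 3.3(3), and at least one extra loop at each node. The nontrivial normalized eigenvalues of $\Gamma$ are at most some absolute constant $\lambda_0<1$ in absolute value.

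Identify each channel with a distinct directed edge of $\Gamma$. The remaining directed edges are dummy channels with empty messages. This gives a set $\mathcal C$ of $12N_1$ channels.

**Packing.** Let $t$ be a constant, chosen below, and apply Construction 6.4 with $D=t\cdot12^t$. Index seats by pairs $(\ell,\vec a)\in[t]\times[12]^t$. Put seat $(u,\ell,\vec a)$ in the group at the end of the walk from $u$ that follows the first $\ell$ letters of $\vec a$.

A message between seats with lengths $\ell$ and $\ell'$ determines a walk of length $\ell+\ell'+1$. This walk is the sender's walk reversed, then the channel, then the receiver's walk. The message also determines a string of $2t-\ell-\ell'$ unused letters. Put messages with the same walk and the same string in one packet.

A packet thus has at most one message for each position along its walk. The packed network is regular and has complexity $k=2^{O(t)}$. Its number of edges is
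$$N_1(2t-1)12^{2t+1}\le2|\mathcal C|D^2/t.$$

**Second moment.** Let $F\subseteq\mathcal C$ have density $\mu$, and take a uniform message of a uniform channel in $F$. The message $j$ positions later in its packet, if there is one, belongs to the $j$-th step of the receiver's walk. That walk is uniformly random, so this step lies in $F$ with probability at most $\mu+\lambda_0^{j-1}$. Summing over pairs of messages,
$$\sum_Pn_F(P)^2\le|F|D^2\Big(1+2t\mu+\frac2{1-\lambda_0}\Big).$$
So (3) holds with an absolute constant $a$.

**Conclusion.** Apply Lemma 6.7 to the packed network, and let $N'$ be the resulting number of nodes, padding so that $N'\ge2N$. The loss is $\Lambda=(\log t)^{O(1)}$, so any $\varepsilon N'$ edges expose at most $2\Lambda\varepsilon|\mathcal C|D^2/t$ packets.

Put $\varepsilon_*=\delta^2/(4a\Lambda)$. For $\varepsilon\le\varepsilon_*$, Lemma 6.6 shows that these packets make $O(\Lambda\varepsilon N/t)$ channels heavy. By Lemma 6.5, each heavy channel exposes at most three edges. For a sufficiently large constant $t$, the total is at most $\varepsilon N/2$.

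With $t$ fixed, all committees, groups and gadgets have constant size and are given by finite tables. This gives the bounds on size and time. ∎

## 7 Perfect zero knowledge for nondeterministic time

**Theorem 7.1** (formal statement of Theorem 1.1). *Fix $\eta>0$ and a finite field $\Sigma$ of characteristic two. There is a constant $Q$ with the following property. Let $T(n)\ge n$ and $b(n)\ge1$ be at most $2^{\mathrm{poly}(n)}$ and computable in time $\mathrm{poly}(n)$. Then every relation in $\mathbf{NTIME}(T)$ has a PCP over $\Sigma$ with these parameters:*

| parameter | value |
|---|---|
| proof length | $\big(\frac{\lvert\Sigma\rvert}{\lvert\Sigma\rvert-1}+\eta\big)b+T\cdot\mathrm{polylog}\,T$ |
| query complexity | $Q$, non-adaptive |
| completeness, soundness error | $1$, $\ 1/2$ |
| verifier time | $\mathrm{poly}(n)$ |
| prover time | $\mathrm{poly}(T+b)$ |
| zero knowledge | perfect, against $b$ queries, with a succinct simulator |

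Consider elementary networks indexed by the instance $x$, with $N$ nodes that can each be described in time $\mathrm{poly}(n)$. Call them *$\gamma$-good* if the following hold.

- A witness can be encoded as a solution in time $\mathrm{poly}(T+b)$.
- If $x$ has no witness, every assignment has more than $\gamma N$ faulty edges.
- Any $q\le\gamma N$ adaptive queries to the encoding can be simulated exactly from $x$, in time $\mathrm{poly}(n+q)$.

### 7.1 Step 1: an inverse polylogarithmic fraction

Let $M$ be a parameter with $T\le M\le\mathrm{poly}(T+b)$. View $x$, followed by a $1$, as the coefficients of a polynomial. Let $\mathrm{Enc}(x)$ be its evaluations at $2M+1$ points of a field of size $O(M)$, written in binary. Different instances of length at most $M$ have encodings at distance more than $M$. Each bit of $\mathrm{Enc}(x)$ is computable in time $\mathrm{poly}(n)$.

Consider the encodings of those instances that have a witness accepted within $M$ steps. They form a language in nondeterministic quasilinear time. Let $\Psi$ be its CSP from Fact 3.2. Take $\mathcal G(\Psi)$, and end each port in a node that fixes it to the corresponding bit of $\mathrm{Enc}(x)$.

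Suppose $x$ has no witness and an assignment has $\varphi\le M/\lambda$ faulty edges. By Theorem 5.1(1), $\mathrm{Enc}(x)$ is within $(\lambda+1)\varphi$ of the encoding of a different instance. So $\varphi>M/(\lambda+1)$.

The ports are known to the simulator, so Theorem 5.1(3) simulates $M/\lambda$ queries. After gate expansion we have a $(1/\mathrm{polylog}\,M)$-good network with between $M$ and $M\cdot\mathrm{polylog}\,M$ nodes.

### 7.2 Step 2: a constant fraction

Theorem 6.8 turns a $\gamma$-good network into a $\min(2\gamma,\varepsilon_*)$-good one. After $O(\log\log M)$ applications we have an $\varepsilon_*$-good network with at most $M(\log M)^c$ nodes, for a constant $c$.

Given a target $b_0\le b+1$ with $b_0\ge2$, choose $M=\max\big(T,\lceil b_0/(\log b_0)^c\rceil\big)$. Continue applying Theorem 6.8 until there are at least $b_0$ nodes. Each application at least doubles the size, so this takes $O(\log\log b_0)$ further steps. The result is $\varepsilon_*$-good and has $N$ nodes, where
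$$b_0\le N\le C'b_0+T\cdot\mathrm{polylog}\,T\tag{5}$$
for an absolute constant $C'$.

Each application multiplies the number of accesses made by the description algorithm and by the simulator by a constant. The total overhead is $\mathrm{polylog}(T+b)=\mathrm{poly}(n)$.

### 7.3 Putting things together

It remains to improve the constant. We spread shares over an expander, in the manner of [AEL95], and hide each bundle of shares in a coset of a code [OW84].

*Proof of Theorem 7.1.* Choose small constants $\eta'>0$ and then $\xi>0$, and apply Step 2 with $b_0=\lceil\xi b\rceil+1$. Write the edge labels as a bit string of square length $N_1\in[3N,12N]$, with zeros in unused positions. Put $\gamma=\varepsilon_*/12$ and $\theta=1-1/|\Sigma|-\eta'$.

Take a $D$-regular graph on $N_1$ vertices whose nontrivial normalized eigenvalues are at most $\sqrt{\gamma\eta'}$ in absolute value. A constant power of the expander in Fact 3.3(3) suffices. Let $K_0$ be such that for every $K\ge K_0$ there is a $\Sigma$-linear code of dimension $D$, length $K$ and distance at least $\theta K$. Random linear codes show that $K_0$ exists. Set
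$$K=\max\Big(K_0,\Big\lceil\frac b{(1-\eta')\theta N_1}\Big\rceil\Big),$$
and let $G$ be a generator matrix of such a code. By (5), $K$ is bounded by a constant.

**The proof string.** Split the bit at each vertex into $D$ uniform additive shares in $\Sigma$, and send one share to each neighbor. A vertex that receives $\vec c\in\Sigma^D$ writes a uniform block $y\in\Sigma^K$ with $Gy=\vec c$. The length is
$$KN_1\le\frac b{(1-\eta')\theta}+K_0N_1.$$
By (5), this meets the claimed bound when $\eta'$ and $\xi$ are small enough.

**Completeness and soundness.** Every string defines an edge labeling: decode the blocks, add the shares, and read any nonzero sum as $1$. The verifier checks $O(1/\varepsilon_*)$ random nodes, reading at most $3DK$ symbols for each. Honest proofs always pass.

If $x$ has no witness, more than $\varepsilon_*N/3$ nodes are violated. Otherwise, giving the violated nodes arbitrary views would produce an assignment with at most $\varepsilon_*N$ faulty edges. So the verifier rejects with probability at least $1/2$.

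**Perfect zero knowledge.** No nonzero codeword is supported on fewer than $\theta K$ positions. So fewer than $\theta K$ symbols of a block are uniform and independent of $\vec c$. Call a block *open* once $\theta K$ of its symbols have been queried. At that point the simulator obtains the block's shares and continues by Lemma 3.8. The shares of a bit are sampled uniformly, except for the last one, which requires reading the bit.

With $b$ queries, at most $(1-\eta')N_1$ blocks are open. Let $F$ be the set of vertices all of whose neighbors have open blocks. There are no edges between $F$ and the remaining blocks, which number at least $\eta'N_1$. The expander mixing lemma gives $|F|\le\gamma N_1\le\varepsilon_*N$.

The simulator of the $\varepsilon_*$-good network supplies these bits, and $q$ queries require at most $Dq$ of them. Every random choice in every simulator is uniform over an affine $\mathbb F_2$-space. So the simulation is exact with fair coins, in strict time $\mathrm{poly}(n+q)$. ∎

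## Appendix A Prior work on zero knowledge PCPs

**Statistical zero knowledge.** Kilian, Petrank and Tardos [KPT97] constructed the first zero knowledge PCPs, for $\mathbf{NP}$ and for $\mathbf{NEXP}$. Their honest verifier is adaptive and their simulation is statistical.

**Perfect zero knowledge at polynomial length.** Gur, O'Connor and Spooner obtained PZK PCPs for $\#\mathbf P$ [GOS24], and then constant-query PZK PCPs for $\mathbf{NP}$ and $\mathbf{NEXP}$ [GOS25]. The latter paper shows that locally computable transformations preserve zero knowledge, with the query bound divided by the locality.

**Perfect zero knowledge at quasilinear length.** Both [GSZ26] and [PF26] combine the tester of [BS08] with Dinur's amplification, which they show *preserves* zero knowledge at a polylogarithmic cost. Park and Fan bound the leakage of their tester with a locator lemma that needs large characteristic. For that reason their exact simulator runs in expected time or may output a failure symbol. Theorem 5.1 plays a similar role here, and its proof does not use their lemma.

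**Large query bounds with many honest queries.** As described in [PF26], Bafna and Vyas (2026) give PCPs of length $N$ that are perfect zero knowledge against $\Omega(N/\log n)$ queries. These use a large alphabet and polynomially many honest queries, and have no efficient simulator.
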